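\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\setenumerate[1]{label=(\roman*)}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\bHomeo}{\widetilde{\mathrm{Homeo}}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\widetilde{\mathcal{S}}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\interior}{\mathrm{int}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\circled}[1]{\raisebox{.5pt}{\textcircled{\raisebox{-.9pt}{#1}}}}

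\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nex}{Example}
\newtheorem*{history}{Historical remark}

\begin{document}

\title{Surgery beyond the concordance stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, away from the prime two, the homotopy groups of the block structure space of a $2$-connected closed manifold of dimension at least eight are realised by fibre bundles in all degrees. From this we deduce results on Euclidean bundles of rank eight and on the Gromoll filtration of exotic spheres.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed manifold of dimension $d$. Write $\Homeo(M)$, $\bHomeo(M)$, and $\hAut(M)$ for its spaces of homeomorphisms, block homeomorphisms, and homotopy automorphisms. The \emph{structure space} $\cS(M)$ and the \emph{block structure space} $\bS(M)$ are the homotopy fibres of the maps from $\rB\Homeo(M)$ and $\rB\bHomeo(M)$ to $\rB\hAut(M)$. They classify homotopically trivialised fibre bundles and block bundles with fibre $M$, and they fit into a fibre sequence
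\begin{equation}\label{equ:main-sequence}
	\bHomeo(M)/\Homeo(M)\lra \cS(M)\lra \bS(M).
\end{equation}
Surgery theory computes the base in all degrees. The fibre is built from spaces of concordances, and algebraic $K$-theory describes it in the concordance stable range (see \cite{WW01}). In that range Burghelea and Lashof \cite{BL82} split \eqref{equ:main-sequence} away from $2$, so that the classes provided by surgery come from fibre bundles.

The stable range is limited, however. Igusa \cite{Igu88} showed that it is at least about $d/3$, and Goodwillie, Krannich, and Kupers \cite{GKK22} showed that rationally it is exactly $d-4$ for $1$-connected spin manifolds with $d>9$. No stability theorem can therefore carry this argument past degree about $d$. We prove that the realisation statement holds nonetheless, in every degree.

\begin{bigthm}\label{thm:main}
Let $M$ be a closed $2$-connected smooth manifold of dimension $d\ge8$. For every $n\ge1$, the cokernel of
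\[
	\pi_n\,\cS(M)\lra \pi_n\,\bS(M)
\]
is a finite $2$-group.
\end{bigthm}

Inserting the surgery-theoretic description of the target, we obtain for all $n\ge2$ a short exact sequence
\[
	0\to \pi_n\big(\bHomeo(M)/\Homeo(M)\big)[\tfrac12]\to \pi_n\,\cS(M)[\tfrac12]\to \widetilde{KO}_{n+d}(M)[\tfrac12]\to 0.
\]

\begin{rem}\label{rem:intro}\
\begin{enumerate}
\item We deduce Theorem \ref{thm:main} from a divisibility theorem that also holds for $d=7$ (see Theorem \ref{thm:divisibility}). The case $d=7$ is lost only when we invoke finite generation.
\item The map in Theorem \ref{thm:main} need not be surjective at the prime $2$, even for $M=S^8$ (see Remark \ref{rem:sharp}).
\item The proof uses no stability theorem for concordances. We map $M$ onto an infinite-dimensional compact metric space $Y$. Concordances that are small when measured in $Y$ turn out to form a contractible system, so small block homeomorphisms can be made fibrewise. On the other hand, $Y$ can be chosen so that a given surgery class becomes small modulo a given odd number.
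\item We do not know whether Theorem \ref{thm:main} holds for all $1$-connected manifolds. The method needs the hypothesis on $\pi_2$, because $K(\bfZ,2)$ is not acyclic in mod $p$ $K$-theory.
\end{enumerate}
\end{rem}

\begin{history}
The idea of killing $L$-homology classes by cell-like maps is due to Dranishnikov, Ferry, and Weinberger \cite{DFW20}. It builds on Dranishnikov's dimension-raising cell-like maps \cite{Dra88} and on the resolutions of Edwards and Walsh \cite{Wal81}. In \cite{DFW20} it is applied to the structure \emph{set}, to find non-homeomorphic manifolds with a common cell-like image. Our space $Y$ is a variant of theirs; we construct it from scratch since we need further properties. The new ingredient is Theorem \ref{thm:contractible} on concordances, which makes the idea work in families.
\end{history}

\subsection*{Euclidean bundles and exotic spheres}
The case of a sphere gives information on $\Top(d)=\Homeo(\bfR^d)$. Weiss \cite{Wei21} discovered that the rational Pontryagin class $p_i$ of an $\bfR^d$-bundle can be nonzero for $i>d/2$. Galatius and Randal-Williams \cite{GRW23} showed that the $p_i$ are algebraically independent on $\rB\Top(d)$ for $d\ge4$, and Krannich and Kupers \cite{KK25} showed that they are detected on spheres. These are rational results. Theorem \ref{thm:main} gives a different construction of such bundles, and it controls all odd primes.

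\begin{bigcor}\label{cor:euclidean}
Let $d\ge8$ and $n\ge1$. Every element in the image of $\pi_n(\rG/\Top)\to\pi_n(\rB\Top)$ lifts to $\pi_n(\rB\Top(d))$ after multiplication by a power of $2$. In particular, for every $i\ge1$ there is an $\bfR^8$-bundle over $S^{4i}$ whose $i$th Hirzebruch class evaluates to a power of $2$.
\end{bigcor}

A $j$-parameter family of diffeomorphisms of $D^d$ is a diffeomorphism of $D^{d+j}$, and so determines a homotopy sphere. This defines the \emph{Gromoll map} $\pi_j\,\Diff_\partial(D^d)\to\Theta_{d+j+1}$. Its images form the Gromoll filtration \cite{Gro66}, and one asks for the smallest disc from which a given sphere arises. Recall that the homotopy spheres of dimension $n$ that bound parallelisable manifolds form a subgroup $\bP_{n+1}$, which can have odd torsion only if $n=4i-1$.

\begin{bigcor}\label{cor:gromoll}
For $i\ge3$, every element of odd order in $\bP_{4i}$ lies in the image of the Gromoll map
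\[
	\pi_{4i-10}\,\Diff_\partial(D^8)\lra\Theta_{4i-1}.
\]
\end{bigcor}

\begin{nex}
The cyclic group $\bP_{100}$ has a subgroup of order $2^{49}-1$. All of these $99$-dimensional spheres arise from $\pi_{90}\,\Diff_\partial(D^8)$.
\end{nex}

Antonelli, Burghelea, and Kahn \cite{ABK72} found some nonzero elements of $\bP_{4i}$ that come from discs of dimension about $2i$. An argument through the concordance stable range cannot use discs much smaller than that. For discs of fixed dimension, Crowley, Schick, and Steimle \cite{CS13,CSS18} showed that certain spheres of order two in dimensions $8j+1$ and $8j+2$ come from $D^6$.

\section{The divisibility theorem and some preliminaries}

In this section we state the result from which Theorem \ref{thm:main} will follow, and we collect what we need from controlled topology. Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge5$.

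\subsection{Concordances and control}
Write $I=[0,1]$ and $X_j=M\times I^j$. A \emph{concordance} of $X_j$ is a homeomorphism $c$ of $X_j\times I=X_{j+1}$ that is the identity on the \emph{bottom} $X_j\times\{0\}$ and on the \emph{side} $\partial X_j\times I$. Concordances form a topological group $\C(X_j)$. We write $\tau(c)$ for the restriction of $c$ to the \emph{top} $X_j\times\{1\}$. A homeomorphism of $X_j$ is \emph{fibrewise} if it commutes with the projection to $I^j$.

We write $|y-y'|$ for the distance in a metric space, and $N_\eps(-)$ for open $\eps$-neighbourhoods. Given a map $q\colon M\to Y$ to a metric space, we also write $q$ for its composition with the projection $X_j\to M$. A point \emph{lies over} $S\subset Y$ if it belongs to $q^{-1}(S)$. We use the following terms.
\begin{enumerate}
\item A map $h$ between subsets of $X_j$ is \emph{$\eps$-small} if $|qh(x)-q(x)|<\eps$ for all $x$. Inverses of $\eps$-small homeomorphisms are $\eps$-small, and the bounds add under composition.
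\item A concordance is \emph{supported over} $S$ if it fixes all points that do not lie over $S$.
\item A \emph{concordance embedding over} an open set $O\subset Y$ is an open embedding of $q^{-1}(O)\subset X_j\times I$ into $X_j\times I$ that is the inclusion on the bottom and the side, and such that the preimage of the top is the top.
\item A map $f\colon X'\to X_j$ is an \emph{$\eps$-equivalence} if it has a homotopy inverse $f'$, with homotopies $ff'\simeq\id$ and $f'f\simeq\id$ whose tracks have diameter less than $\eps$ after applying $q$ and $qf$ respectively.
\end{enumerate}

\subsection{Statement of the main theorem}\label{sec:statement}
Fix $k\ge2$. We recall the standard description of the connecting homomorphism of \eqref{equ:main-sequence},
\[
	\partial\colon \pi_{k+1}\,\bS(M)\lra \pi_k\big(\bHomeo(M)/\Homeo(M)\big).
\]
Elements of the target are represented by concordances $c\in\C(X_{k-1})$ for which $\tau(c)$ is fibrewise. Addition is induced by composition, and also by juxtaposition in the first coordinate of $I^k$. The class $[c]$ vanishes if $c$ is isotopic relative to $\partial X_k$ to a fibrewise homeomorphism. It also vanishes if $c=\tau(b)$ for some $b\in\C(X_k)$.

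An element $x$ of the source is represented by a homotopy $G\colon X_k\times I\to X_k\times I$, relative to $\partial X_k$, from the identity to a homeomorphism $g$ of $X_k$. Then $\partial x=[g]$.

\begin{thm}\label{thm:divisibility}
If $M$ is $2$-connected, $d\ge7$, and $k\ge2$, then every element in the image of $\partial$ is divisible by every odd integer.
\end{thm}

\subsection{Previous results in controlled topology}
Let $r\colon B'\to B$ be a map to a metric space. A map $u\colon X\to B'$ is \emph{$UV^n(\eps)$ over $B$} if it has the following lifting property. Suppose that $(P,Q)$ is a compact polyhedral pair of dimension at most $n+1$, and that $\alpha\colon P\to B'$ and $\alpha_0\colon Q\to X$ satisfy $u\alpha_0=\alpha|_Q$. Then $\alpha_0$ extends to $\bar\alpha\colon P\to X$ such that $u\bar\alpha$ is homotopic to $\alpha$ relative to $Q$, by a homotopy whose tracks have diameter less than $\eps$ in $B$.

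We call $u$ a \emph{$UV^n$-map} if it is $UV^n(\eps)$ over $B'$ for every $\eps>0$. In that case preimages of contractible open sets are $n$-connected. The following controlled form of a theorem of Bestvina and Walsh is the main result of \cite{BFM13}, specialised to manifolds and to $n=2$.

\begin{thm}[Bryant--Ferry--Mio]\label{thm:BFM}
There is a constant $K$ with the following property. Let $d\ge7$, let $B'$ be a connected finite polyhedron, and let $r\colon B'\to B$ be a map to a metric space. If $u\colon M\to B'$ is $UV^2(\eps)$ over $B$, then $u$ is homotopic to a $UV^2$-map by a homotopy whose tracks have diameter at most $K\eps$ in $B$.
\end{thm}

Next we need the controlled $h$-cobordism theorem \cite[Theorem 2.7]{Qui79}, together with its relative form in which a product structure is prescribed over part of the control space \cite[Section 1]{Qui82} (see also \cite{Cha83}). There are no obstructions, since the local fundamental groups are trivial. We state the two cases that we use. They concern the cobordism $X_j\times I$, with control map $qf$ in the first case and $q$ in the second.

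\begin{thm}[Quinn]\label{thm:quinn}
Let $q\colon M\to B$ be a $UV^1$-map to a finite polyhedron. For every $j\ge0$ and $\eps>0$ there is a $\delta>0$ such that the following hold.
\begin{enumerate}
\item\label{quinn:i} Let $f$ be a self-map of $X_j\times I$ that is a $\delta$-equivalence. Assume that it is the identity on the side, and that it restricts to a homeomorphism $f_0$ of the bottom and to a $\delta$-equivalence of the top. Then there is a $c\in\C(X_j)$ with $|qfc(x,t)-qf_0(x)|<\eps$ for all $(x,t)$.
\item\label{quinn:ii} For every closed $C\subset B$, every $\delta$-small concordance embedding over $N_\eps(C)$ agrees over $C$ with an $\eps$-small concordance of $X_j$.
\end{enumerate}
\end{thm}

In \ref{quinn:ii} the number $\delta$ is independent of $C$, because it suffices to treat the finitely many subcomplexes of a fine triangulation of $B$.

Let $\bfL$ be the $4$-periodic quadratic $L$-theory spectrum of $\bfZ$. By a \emph{normal cobordism} we mean a degree one normal map of topological manifolds $V\to X_k\times I$ that is a product homeomorphism over the side. Its \emph{ends} are the restrictions over the bottom and the top. The following is the content of the controlled surgery sequence \cite[Theorem 1 and Section 4]{PQR03} (see also \cite{Fer10}). Note that the dimension of $B$ is unrestricted.

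\begin{thm}[Pedersen--Quinn--Ranicki]\label{thm:surgery}
Let $q\colon M\to B$ be a $UV^1$-map to a finite polyhedron. For every $k\ge0$ and $\eps>0$ there is a $\delta>0$ such that each normal cobordism $V$ whose ends are $\delta$-equivalences has an obstruction $\sigma_B(V)\in H_{d+k+1}(B;\bfL)$, with the following properties.
\begin{enumerate}
\item It is invariant under normal bordism relative to the boundary, additive under gluing, and natural in $B$. For $B$ a point it is the usual surgery obstruction.
\item\label{surgery:ii} If it vanishes, then $V$ is normally bordant relative to the boundary to an $\eps$-equivalence.
\item\label{surgery:iii} For every $0<\delta'\le\delta$, every class in $H_{d+k+1}(B;\bfL)$ is the obstruction of a normal cobordism from the identity to a $\delta'$-equivalence.
\end{enumerate}
\end{thm}

We use isotopy extension only in its local, uncontrolled form \cite[Theorem 5.1 and Section 7]{EK71} (see also \cite{Sie72}).

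\begin{thm}[Edwards--Kirby]\label{thm:EK}
Let $q\colon M\to Y$ be a map to a compact metric space, and let $C\subset O\subset Y$ with $C$ compact and $O$ open. Let $e_b$ be a continuous family of concordance embeddings over $O$ such that $e_{b_0}$ is the inclusion. Then, for $b$ near $b_0$, there is a continuous family of concordances $g_b$ with $g_{b_0}=\id$ such that $g_b$ agrees with $e_b$ over $C$.
\end{thm}

\subsection{Acyclic spaces}\label{sec:acyclic}
For an odd integer $m\ge1$, let $h_*$ be $\bfL$-homology with $\bfZ/m$-coefficients. Since $\bfL[\tfrac12]\simeq KO[\tfrac12]$, the theorem of Anderson and Hodgkin \cite{AH68} gives
\[
	\widetilde h_*\big(K(A,n)\big)=0\qquad\text{for every abelian group $A$ and every $n\ge3$.}
\]

For a space $X$, let $R(X)$ be the realisation of the simplicial set of integral linear combinations of singular simplices with coefficient sum $1$, glued to $X$ along $|\Sing(X)|\to X$ (compare \cite[Chapter I]{BK72}). This is a functor with a natural map $X\to R(X)$. The map is injective on integral homology, since multiplying out linear combinations gives a retraction on chains. If $X$ is connected, then $R(X)$ is weakly equivalent to $\prod_n K(\widetilde H_n(X),n)$, and $X\to R(X)$ induces the Hurewicz homomorphism. For a $2$-connected manifold $X$, it follows that $X\to R(X)$ is $3$-connected and that $\widetilde h_*(R(X))=0$.

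\section{The proof of the divisibility theorem}

We fix an odd integer $m\ge1$ and assume that $M$ is $2$-connected with $d\ge7$. The proof has four steps.
\begin{enumerate}[label=\protect\circled{\arabic*}]
\item We construct a map $q\colon M\to Y$ with cellular fibres, such that a given $\bfL$-homology class becomes divisible by $m$ in polyhedral approximations to $Y$.
\item We show that families of concordances that are small over $Y$ can be contracted through small concordances.
\item We deduce that small homeomorphisms of $M\times I^k$ can be made fibrewise.
\item We use controlled surgery to write $\partial x$ as the sum of an $m$-fold multiple and the class of a small homeomorphism.
\end{enumerate}

\subsection*{Step \protect\circled{1}: A cellular quotient}
The space $Y$ will be an inverse limit of polyhedra. The next lemma passes from one polyhedron to the next.

\begin{lem}\label{lem:refine}
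Let $q\colon M\to B$ be a $UV^2$-map to a finite polyhedron, and let $\xi\in h_*(M)$ satisfy $q_*\xi=0$. For every $\eps>0$ there are a finite polyhedron of the form $B'=B''\times I^3$, a map $r\colon B'\to B$, and a $UV^2$-map $q'\colon M\to B'$ such that
\begin{enumerate}
\item\label{refine:i} $|rq'(x)-q(x)|<\eps$ for all $x\in M$,
\item\label{refine:ii} $q'_*\xi=0$, and
\item\label{refine:iii} $B'$ is covered by contractible open sets $V$ such that, for every $b\in V$, the set $q'^{-1}(V)$ is contained in $q^{-1}(N_\eps(r(b)))$ and the inclusion is zero on reduced integral homology.
\end{enumerate}
\end{lem}

\begin{proof}
Triangulate $B$ so that the open stars $\st(\sigma)$ of its simplices have diameter less than $\lambda$. We write $O(\lambda)$ for a quantity bounded by a universal multiple of $\lambda$. The open sets $M_\sigma=q^{-1}(\st(\sigma))$ are $2$-connected.

We first attach cells of dimension at least $4$ to $M$, each labelled by a simplex of $B$, to obtain a space $Z$. Write $Z_\sigma$ for the union of $M_\sigma$ with the cells whose label contains $\sigma$. The cells labelled $\sigma$ will be attached to $Z_\sigma$, and there will be compatible weak equivalences $Z_\sigma\to R(M_\sigma)$ under $M_\sigma$. We proceed by descending induction on $\dim\sigma$. The union of $M_\sigma$ with the cells whose label strictly contains $\sigma$ is $2$-connected. Its map to $R(M_\sigma)$ is onto on $\pi_3$ by Section \ref{sec:acyclic}, so it is $3$-connected. We make it a weak equivalence by attaching cells of dimension at least $4$, and we label these by $\sigma$. As stars are contractible, $q$ extends cell by cell to a map $r_Z\colon Z\to B$ with $r_Z(Z_\sigma)\subset\st(\sigma)$.

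For a set $A$ of vertices, put $M_A=\bigcup_{v\in A}M_v$ and $Z_A=\bigcup_{v\in A}Z_v$. The space $Z$ has three properties.
\begin{enumerate}[label=(\alph*)]
\item\label{Z:a} The map $r_Z$ is an $h_*$-isomorphism. Indeed, the cover $\{Z_v\}$ has Mayer--Vietoris sequences, because the $M_v$ are open in $M$ and the $Z_v/M_v$ are subcomplexes of $Z/M$. Its nonempty intersections are the $Z_\sigma$, and each $Z_\sigma\to\st(\sigma)$ is an $h_*$-isomorphism by Section \ref{sec:acyclic}.
\item\label{Z:b} The inclusion $M_A\subset Z_A$ is injective on integral homology, because $M_A\to R(M_A)$ factors through it.
\item\label{Z:c} A map from a compact polyhedron of dimension at most $3$ to a relative subcomplex of $(Z,M)$ can be pushed into $M$ within that subcomplex, keeping the preimage of $M$ fixed, with tracks of diameter less than $\lambda$ in $B$. To see this, push it off one cell at a time. A point that starts in $Z_\sigma$ stays in $Z_\sigma$.
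\end{enumerate}

By \ref{Z:a}, the class $\xi$ vanishes in a finite relative subcomplex $Z_0\supset M$. Simplicial approximation of the attaching maps gives a finite polyhedron $B''\supset M$ and a map $B''\to Z_0$ that is a homotopy equivalence relative to $M$, with tracks of diameter less than $\lambda$ in $B$. Put $B'=B''\times I^3$, let $\beta\colon B'\to Z_0$ be the resulting map, and put $r=r_Z\beta$. By \ref{Z:c}, the inclusion $u\colon M\to B''\times\{0\}\subset B'$ is $UV^2(O(\lambda))$ over $B$. By Theorem \ref{thm:BFM}, it is homotopic to a $UV^2$-map $q'$ with tracks of diameter $O(\lambda)$ in $B$. This gives \ref{refine:ii}, and also \ref{refine:i} if $\lambda$ is small.

Finally, let $V\subset B'$ be a contractible open set such that $r(V)$ has diameter less than $\lambda$, and let $b\in V$. On $q'^{-1}(V)$ the map $u$ is homotopic to $q'$, which lands in $V$. Applying $\beta$, we find that the inclusion $q'^{-1}(V)\subset Z$ is nullhomotopic inside $r_Z^{-1}(N)$, for a ball $N$ of radius $O(\lambda)$ around $r(b)$. Let $A$ be the set of vertices whose stars meet $N$. Then $r_Z^{-1}(N)\subset Z_A$, so by \ref{Z:b} the inclusion $q'^{-1}(V)\subset M_A$ is zero on reduced homology. For small $\lambda$ we have $M_A\subset q^{-1}(N_\eps(r(b)))$, which proves \ref{refine:iii}.
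\end{proof}

Recall that a compact set $F\subset M$ is \emph{cellular} if each of its neighbourhoods contains a closed $d$-ball with $F$ in its interior.

\begin{prop}\label{prop:quotient}
Let $\eta\in H_n(M;\bfL)$ be a class that maps to zero in $L_n(\bfZ)$. There are a compact metric space $Y$ and a surjection $q\colon M\to Y$ with the following properties.
\begin{enumerate}
\item\label{quot:i} The fibres of $q$ are cellular.
\item\label{quot:ii} Let $j\ge0$, and let $C\subset O\subset Y$ with $C$ compact and $O$ open. For every $\eps>0$ there is a $\delta>0$ such that every $\delta$-small concordance embedding over $O$ agrees over $C$ with an $\eps$-small concordance of $X_j$.
\item\label{quot:iii} For every $\eps>0$ there are a $UV^1$-map $q_B\colon M\to B$ to a finite polyhedron and a $\delta>0$ such that $(q_B)_*\eta$ is divisible by $m$, and such that $|q_B(x)-q_B(x')|<\delta$ implies $|q(x)-q(x')|<\eps$.
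\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi\in h_n(M)$ be the reduction of $\eta$. Let $B_0$ be a point. Since $M$ is $2$-connected, $q_0\colon M\to B_0$ is a $UV^2$-map, and it kills $\xi$. Given $q_i\colon M\to B_i$, we choose $\eps_i>0$ as described below and apply Lemma \ref{lem:refine} with $\eps=\eps_i$. This gives $q_{i+1}\colon M\to B_{i+1}$ and $r_i\colon B_{i+1}\to B_i$. We add the pullback of the metric of $B_i$ to that of $B_{i+1}$, so that $r_i$ does not increase distances.

We put $\eps_0=1$. For $i\ge1$ we choose $\eps_i\le\eps_{i-1}/2$ so small that the following hold.
\begin{enumerate}[label=(\alph*)]
\item\label{eps:a} Every closed ball of radius $3\eps_i$ in $B_i$ lies in one of the sets $V$ of Lemma \ref{lem:refine} \ref{refine:iii}.
\item\label{eps:b} Theorem \ref{thm:quinn} \ref{quinn:ii} holds for $q_i$ and all $j\le i$, with $\eps=2^{-i}$ and $\delta=5\eps_i$.
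\item\label{eps:c} For every $y\in B_i$, every map $D^2\to B_i$ can be changed on the preimage of $N_{2^{-i}}(y)$, within that ball, so as to miss $N_{4\eps_i}(y)$.
\end{enumerate}
To achieve \ref{eps:c}, note that a $2$-disc can be pushed off any point of $B_i$ by general position in the factor $I^3$. It can then be pushed radially out of a small conical neighbourhood of that point, inside a slightly larger one. Take $4\eps_i$ below a Lebesgue number of a cover by such neighbourhoods.

Let $Y$ be the inverse limit of the $B_i$, with the metric $|y-y'|=\sup_i\min(2^{-i},|y_i-y_i'|)$. The compositions $M\to B_l\to B_i$ converge uniformly as $l\to\infty$, to a map within $2\eps_i$ of $q_i$. These limits are the components of a map $q\colon M\to Y$. Since $\eps_i\le2^{-i}$, we have for all $x,x'\in M$ and $y\in Y$
\begin{align}
	|q(x)-y|&\le|q_i(x)-y_i|+2\cdot2^{-i},\label{equ:est1}\\
	|q(x)-q(x')|&\le|q_i(x)-q_i(x')|+4\cdot2^{-i},\label{equ:est2}\\
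	|q(x)-q(x')|<\eps_i\ &\Longrightarrow\ |q_i(x)-q_i(x')|<5\eps_i.\label{equ:est3}
\end{align}

Property \ref{quot:iii} follows from \eqref{equ:est2}, by taking $q_B=q_i$ for large $i$. For \ref{quot:ii}, choose $i\ge\max(j,1)$ such that $5\cdot2^{-i}$ is less than $\eps$ and less than the distance from $C$ to $Y\setminus O$. Put $\delta=\eps_i$ and $C'=q_i(q^{-1}(C))$. By \eqref{equ:est2} and \eqref{equ:est3}, a $\delta$-small concordance embedding over $O$ restricts to one over $N_{2^{-i}}(C')$ that is $5\eps_i$-small with respect to $q_i$. The concordance provided by \ref{eps:b} is $\eps$-small with respect to $q$, by \eqref{equ:est2}.

It remains to prove \ref{quot:i}. Fix $y\in Y$, and put $F=q^{-1}(y)$ and $U_i=q_i^{-1}(N_{3\eps_i}(y_i))$, so that $F\subset U_i$. Let $W_i$ be the preimage under $q_i$ of a set $V$ as in \ref{eps:a}, chosen for the ball around $y_i$. Then $W_i$ is simply connected, we have
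\[
	\overline{U}_{i+1}\subset W_{i+1}\subset U_i\subset W_i,
\]
and the middle inclusion is zero on reduced homology. The $U_i$ are nonempty, so by compactness and \eqref{equ:est1} the set $F$ is nonempty and the $W_i$ form a basis of its neighbourhoods. The Hurewicz theorem for $UV$-properties shows that $F$ is cell-like (see \cite{Lac77}).

By McMillan's cellularity criterion \cite{McM64,Lac77}, it now suffices to show the following: if $O$ is an open neighbourhood of $y$ and $W_l\subset q^{-1}(O)$, then every loop $\gamma$ in $W_l\setminus F$ is nullhomotopic in $q^{-1}(O)\setminus F$. Extend $\gamma$ to $\Delta\colon D^2\to W_l$. For large $i$, the loop $q_i\gamma$ misses $N_{2^{-i}}(y_i)$ by \eqref{equ:est1}. Change $q_i\Delta$ as in \ref{eps:c}. Since $q_i$ is a $UV^1$-map, the result lifts up to an error of $\eps_i$ to a map $\Delta'\colon D^2\to M$ that extends $\gamma$. This map misses $U_i$, and hence $F$. By \eqref{equ:est2}, the maps $q\Delta'$ and $q\Delta$ are $7\cdot2^{-i}$-close, so $\Delta'$ lands in $q^{-1}(O)$ for large $i$.
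\end{proof}

\subsection*{Step \protect\circled{2}: Contracting small concordances}
In this step and the next, $q\colon M\to Y$ is any surjection onto a compact metric space with the properties \ref{quot:i} and \ref{quot:ii} of Proposition \ref{prop:quotient}. Fix $j\ge0$. We write $\C_\eps(S)\subset\C(X_j)$ for the subspace of $\eps$-small concordances that are supported over $S$.

\begin{thm}\label{thm:contractible}
The following statement holds for all $k\ge0$.
\begin{itemize}
\item[$(\mathbf{H}_k)$] Let $S\subset O\subset Y$ with $S$ compact and $O$ open. For every $\eps>0$ there is a $\delta>0$ such that every map $S^k\to\C_\delta(S)$ is homotopic in $\C_\eps(O)$ to the constant map at the identity.
\end{itemize}
\end{thm}

We prove this together with a controlled isotopy extension property for concordance embeddings.
\begin{itemize}
\item[$(\mathbf{E}_k)$] Let $C\subset O\subset Y$ with $C$ compact and $O$ open. For every $\eps>0$ there is a $\delta>0$ such that every continuous family $(e_b)_{b\in S^k}$ of $\delta$-small concordance embeddings over $O$ agrees over $C$ with a continuous family of $\eps$-small concordances.
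\end{itemize}
The theorem follows by induction on $k$ from the next two lemmas. The first is modelled on the proof that a microfibration with contractible fibres is a fibration \cite{Wei05}. It has no hypothesis when $k=0$.

\begin{lem}\label{lem:H-to-E}
If $(\mathbf{H}_i)$ holds for all $i<k$, then $(\mathbf{E}_k)$ holds.
\end{lem}

\begin{proof}
Choose compact sets $C=C_k\subset C_{k-1}\subset\dots\subset C_{-1}\subset O$, each contained in the interior of the next. Put $\eps_k=\eps$. For $i=k-1,\dots,0$ in turn, use $(\mathbf{H}_i)$ to choose $\eps_i\le\eps_{i+1}/2$ such that every map
\[
	S^i\lra\C_{2\eps_i}(Y\setminus\interior(C_i))\qquad\text{extends to}\qquad D^{i+1}\lra\C_{\eps_{i+1}/2}(Y\setminus C_{i+1}).
\]
Let $\delta$ be given by Proposition \ref{prop:quotient} \ref{quot:ii} for $C_{-1}\subset O$ and $\eps_0$.

For each $b_0\in S^k$ there is an $\eps_0$-small concordance $c$ that agrees with $e_{b_0}$ over $C_{-1}$. Apply Theorem \ref{thm:EK} to the family $c^{-1}e_b$ over $\interior(C_{-1})$, and compose the result with $c$. For $b$ near $b_0$, this gives a continuous family of $\eps_0$-small concordances that agree with $e_b$ over $C_0$. Triangulate $S^k$ so finely that each simplex $\rho$ carries such a family $c^\rho_b$.

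By induction on $i$, we construct on the $i$-skeleton a family $c_b$ of $\eps_i$-small concordances that agree with $e_b$ over $C_i$. On a vertex $\rho$ we take $c^\rho_b$. For an $(i+1)$-simplex $\rho$, the concordances $(c_b^\rho)^{-1}c_b$ with $b\in\partial\rho$ are $2\eps_i$-small and are the identity over $C_i$. They therefore extend to a map $\rho\to\C_{\eps_{i+1}/2}(Y\setminus C_{i+1})$. Composing with $c^\rho_b$ extends the family $c_b$ over $\rho$, as required.
\end{proof}

\begin{lem}\label{lem:E-to-H}
If $(\mathbf{E}_k)$ holds, then $(\mathbf{H}_k)$ holds.
\end{lem}

\begin{proof}
We first prove a fragmentation statement. Suppose that the compact set $S$ is covered by open sets $O_1,\dots,O_l$. We claim that for every $\eps'>0$ there is a $\delta>0$ such that every $c\colon S^k\to\C_\delta(S)$ is a pointwise product $c_1\cdots c_l$ of maps $c_a\colon S^k\to\C_{\eps'}(O_a)$.

This is clear for $l=1$. For $l>1$, choose a compact set $S'\subset O_2\cup\dots\cup O_l$ whose interior contains $S\setminus O_1$. The compact sets $A_0=Y\setminus O_1$ and $A_1=Y\setminus\interior(S')$ satisfy $A_0\cap A_1\cap S=\varnothing$. They therefore have open neighbourhoods $V_0$ and $V_1$ such that $V_0\cap S$ and $V_1\cap S$ have positive distance. Take $\delta$ below this distance. For $b\in S^k$, let $e_b$ be the inclusion over $V_0$ and $c(b)$ over $V_1$. The two prescriptions agree over $V_0\cap V_1$, since this set misses $S$.

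The map $e_b$ is injective. Indeed, suppose that $c(b)(x)=x'$ with $x\neq x'$, where $x$ lies over $V_1$ and $x'$ lies over $V_0$. Then $c(b)$ moves both points, so both lie over $S$, and this contradicts the choice of $\delta$. Thus $e_b$ is a family of $\delta$-small concordance embeddings over $V_0\cup V_1$. By $(\mathbf{E}_k)$, it agrees over $A_0\cup A_1$ with a family of concordances $c_1$. Then $c_1$ is supported over $O_1$, and $c_1^{-1}c$ is supported over $S'$. Both are as small as we wish if $\delta$ is small enough, so the claim follows by induction on $l$.

Now let $S\subset O$ and $\eps$ be as in $(\mathbf{H}_k)$. As the fibres of $q$ are cellular and $q$ is a closed map, we can cover $S$ by open sets $O_1,\dots,O_l$ for which there are closed $d$-balls $D_a$ with
\[
	q^{-1}(O_a)\subset\interior(D_a)\subset D_a\subset q^{-1}(O)\qquad\text{and}\qquad \mathrm{diam}\,q(D_a)<\eps/2.
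\]
Apply the claim with $\eps'=\eps/(2l)$. Each $c_a$ is then a family of concordances of the ball $D_a\times I^j$, extended by the identity. The Alexander trick contracts it to the identity through concordances of this ball, and all of these are $\eps/2$-small. We contract the factors \emph{one at a time}. At each moment one factor is $\eps/2$-small and the others are $\eps'$-small, so the product stays in $\C_\eps(O)$.
\end{proof}

\subsection*{Step \protect\circled{3}: Straightening}
The next argument is a controlled form of the usual filtration of block homeomorphisms by the number of coordinates that they preserve (compare \cite{Hat78}).

\begin{prop}\label{prop:straighten}
For every $k\ge1$ and $\eps>0$ there is a $\delta>0$ with the following property. Every $\delta$-small homeomorphism $h$ of $X_k$ that is fibrewise over $\partial I^k$ is isotopic to a fibrewise homeomorphism, relative to $\partial X_k$ and through $\eps$-small homeomorphisms.
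\end{prop}

\begin{proof}
Suppose that $h$ preserves the first $i$ coordinates of $I^k$, where $0\le i<k$. We isotope it so that it preserves the first $i+1$ coordinates, through homeomorphisms that are as small as we wish if $\delta$ is small enough. Doing so $k$ times proves the claim.

Let $\Lambda\subset\partial I^k$ be the union of all faces other than $\{t_{i+1}=1\}$. Over $\Lambda$, the map $h$ is a family of homeomorphisms of $M$. Pulling this family back along a retraction $I^k\to\Lambda$ gives a $\delta$-small fibrewise homeomorphism $g$ of $X_k$. The composition $c=g^{-1}h$ is the identity over $\Lambda$. Taking $t_{i+1}$ as the concordance direction, we may view it as a map
\[
	c\colon (I^i,\partial I^i)\lra\big(\C(X_{k-i-1}),\id\big)
\]
with $2\delta$-small values.

By Theorem \ref{thm:contractible} with $S=O=Y$, there is a homotopy $c_s$ from $c_0=\id$ to $c_1=c$ through small concordances. We make it relative to $\partial I^i$ by multiplying with the inverse of its value at the basepoint of $I^i/\partial I^i$. Let $\ell_s$ be the homeomorphism of $X_k$ that is given by $\tau(c_{st})$ on the level $\{t_{i+1}=t\}$. It preserves the first $i+1$ coordinates, and it agrees with $c_s$ on $\partial X_k$. Hence
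\[
	h_s=g\,c_s\,\ell_s^{-1}\,\ell_1
\]
is an isotopy relative to $\partial X_k$ through small homeomorphisms. It joins $h_1=h$ to $h_0=g\ell_1$, which preserves the first $i+1$ coordinates.
\end{proof}

\subsection*{Step \protect\circled{4}: Controlled surgery}
Fix $k\ge2$ and $x\in\pi_{k+1}\,\bS(M)$. Represent $x$ by a homotopy $G$ from the identity of $X_k$ to a homeomorphism $g$, as in Section \ref{sec:statement}. Regard $G$ as a normal cobordism. Its ends are homeomorphisms, so using the identity of $M$ as control map we obtain a class
\[
	\eta=\sigma_M(G)\in H_{d+k+1}(M;\bfL).
\]
This class maps to zero in $L_{d+k+1}(\bfZ)$, because $G$ is a homotopy equivalence.

We write $\mu(-)$ for the juxtaposition of $m$ copies of a map in the first coordinate of the cube. This operation respects composition, and it does not change how small a map is. It commutes with $\tau$, since $k\ge2$.

\begin{lem}\label{lem:surgery}
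Let $q\colon M\to B$ be a $UV^1$-map to a finite polyhedron such that $q_*\eta$ is divisible by $m$. For every $\eps>0$ there are $c,c'\in\C(X_{k-1})$ and a homeomorphism $g'$ of $X_k$ that is the identity on $\partial X_k$, such that
\[
	\mu(c)=g'c',\qquad [g']=-\partial x,\qquad\text{and $\tau(c)$ and $c'$ are $\eps$-small.}
\]
\end{lem}

\begin{proof}
We apply Theorems \ref{thm:quinn} and \ref{thm:surgery} a fixed number of times, starting from a number $\delta>0$. We write $\approx$ for closeness of maps to $B$, up to an error that can be made arbitrarily small by the choice of $\delta$.

Write $q_*\eta=my$. By Theorem \ref{thm:surgery} \ref{surgery:iii}, the class $y$ is the obstruction of a normal cobordism from the identity to a $\delta$-equivalence. The image of $y$ in $L_{d+k+1}(\bfZ)$ is killed by $m$, so it is zero, as this group has no odd torsion. By ordinary surgery relative to the boundary, we may thus assume that the normal cobordism is a homotopy equivalence. Its source is then a product, by the $h$-cobordism theorem. So we have a homotopy $F$, relative to $\partial X_k$, from the identity to a $\delta$-equivalence $f\colon X_k\to X_k$, with $\sigma_B(F)=y$.

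Theorem \ref{thm:quinn} \ref{quinn:i}, applied to $f$ on $X_k=X_{k-1}\times I$, gives a concordance $c\in\C(X_{k-1})$ with $qfc\approx q$. As $f$ is the identity on the top, we get $q\tau(c)\approx q$. Juxtaposing, we also get
\begin{equation}\label{equ:first-product}
	q\,\mu(f)\,\mu(c)\approx q.
\end{equation}

Next, concatenate the reverse of $G$ with $\mu(F)$. The result is a homotopy from $g$ to $\mu(f)$, and its obstruction is $-q_*\eta+my=0$. By Theorem \ref{thm:surgery} \ref{surgery:ii}, it is normally bordant relative to the boundary to a $\delta'$-equivalence $\Phi\colon V\to X_k\times I$, where $\delta'$ is small with $\delta$. The bordism has an ordinary surgery obstruction in $L_{d+k+2}(\bfZ)$, which we remove by connected sum with a closed Milnor or Kervaire manifold. Surgery and the $h$-cobordism theorem then identify $V$ with $X_k\times I$ relative to the boundary.

We apply Theorem \ref{thm:quinn} \ref{quinn:i} to $\Phi$ and restrict to the top. This gives a concordance $b\in\C(X_k)$ with $q\,\mu(f)\,\tau(b)\approx qg$. The homeomorphism $g'=\tau(b)g^{-1}$ therefore satisfies $[g']=-[g]=-\partial x$ and
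\begin{equation}\label{equ:second-product}
	q\,\mu(f)\,g'\approx q.
\end{equation}
Put $c'=g'^{-1}\mu(c)$. By \eqref{equ:second-product} and \eqref{equ:first-product}, we have $qc'\approx q\,\mu(f)\,g'c'=q\,\mu(f)\,\mu(c)\approx q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisibility}]
Apply Proposition \ref{prop:quotient} to $\eta$, to obtain $q\colon M\to Y$. By part \ref{quot:iii} of that proposition, we can choose $c$, $c'$, and $g'$ as in Lemma \ref{lem:surgery} such that $\phi=\tau(c)$ and $c'$ are as small over $Y$ as we wish.

Proposition \ref{prop:straighten} for $X_{k-1}$ gives an isotopy $\phi_t$, relative to the boundary and through small homeomorphisms, from $\phi$ to a fibrewise homeomorphism $\psi$. Let $a\in\C(X_{k-1})$ be the concordance that is $\phi^{-1}\phi_t$ on the level $t$. It is small, and $\tau(ca)=\psi$. So $ca$ represents an element of $\pi_k(\bHomeo(M)/\Homeo(M))$, and in this group
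\[
	m\cdot[ca]=[\mu(c)\mu(a)]=[g']+[c'\mu(a)]=-\partial x+[c'\mu(a)].
\]
The homeomorphism $c'\mu(a)$ is as small as we wish. It is fibrewise over $\partial I^k$, since its top is $\mu(\psi)$. By Proposition \ref{prop:straighten} for $X_k$, its class vanishes. Hence $\partial x$ is divisible by $m$.
\end{proof}

\section{Applications to homeomorphisms and diffeomorphisms}

In this section we deduce the results stated in the introduction.

\subsection{Structure spaces}
Kupers \cite{Kup19} showed that the homotopy groups of $\Homeo(M)$ in positive degrees are finitely generated if $M$ is a closed $2$-connected smooth manifold of dimension $d\neq4,5,7$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $\bHomeo(M)/\Homeo(M)$ is $1$-connected, by the topological version of Cerf's theorem \cite{Cer70,BL74}. This settles the case $n\le2$.

Let $n=k+1\ge3$. The groups $\pi_i\,\hAut(M)$ and $\pi_i\,\bS(M)$ are finitely generated for $i\ge1$, by obstruction theory and surgery theory respectively. By Kupers' theorem, $\pi_k\,\cS(M)$ is then finitely generated, and by \eqref{equ:main-sequence} so is the abelian group $\pi_k(\bHomeo(M)/\Homeo(M))$. In a finitely generated abelian group, the elements that are divisible by every odd integer form a finite $2$-group. The cokernel in question is isomorphic to the image of $\partial$, so the claim follows from Theorem \ref{thm:divisibility}.
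\end{proof}

\subsection{Euclidean bundles}
The normal invariant of an element of $\pi_n\,\bS(S^d)$ lies in the group
\[
	[S^n\wedge S^d_+,\rG/\Top]\cong\pi_n(\rG/\Top)\oplus\pi_{n+d}(\rG/\Top),
\]
and the surgery obstruction is an isomorphism on the second summand. By the surgery sequence, restriction to $S^n\times\{*\}$ therefore gives an isomorphism $\pi_n\,\bS(S^d)\cong\pi_n(\rG/\Top)$.

\begin{proof}[Proof of Corollary \ref{cor:euclidean}]
Let $z\in\pi_n(\rG/\Top)$. By Theorem \ref{thm:main}, for some $a\ge0$ there are a topological $S^d$-bundle $E\to S^n$ and a fibre homotopy equivalence $f\colon E\to S^n\times S^d$ whose normal invariant restricts to $2^az$. Choose a section $s$ of $E$ such that $fs$ is homotopic to the constant section.

The pullback along $s$ of the vertical tangent microbundle is an $\bfR^d$-bundle over $S^n$, and it is stably equivalent to $s^*TE$. As $S^n\times S^d$ is stably parallelisable, the stable class of $s^*TE$ is, up to sign, the image of $2^az$ in $\pi_n(\rB\Top)$. This proves the first claim. The second follows because the $i$th Hirzebruch class evaluates to $\pm8$ on the image of a generator of $\pi_{4i}(\rG/\Top)$ (see \cite{KS77,MM79}).
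\end{proof}

\subsection{The Gromoll filtration}
Morlet's theorem gives an isomorphism $\pi_j\,\Diff_\partial(D^d)\cong\pi_{j+d+1}(\Top(d)/\rO(d))$ for $d\ge5$. Under it, the Gromoll map corresponds to the stabilisation map to $\pi_{j+d+1}(\Top/\rO)\cong\Theta_{j+d+1}$ (see \cite{BL74,CS13}).

\begin{proof}[Proof of Corollary \ref{cor:gromoll}]
The group $\bP_{4i}$ is the image of the composition
\[
	\pi_{4i}(\rG/\Top)\lra\pi_{4i}(\rB\Top)\lra\pi_{4i-1}(\Top/\rO).
\]
It is cyclic, generated by the Milnor sphere $\Sigma$. By Corollary \ref{cor:euclidean} and naturality of the connecting homomorphism, some multiple $2^a\Sigma$ lies in the image of $\pi_{4i-1}(\Top(8)/\rO(8))$. The subgroup generated by $2^a\Sigma$ contains all elements of odd order.
\end{proof}

\begin{rem}\label{rem:sharp}
Two of the restrictions in these results are necessary.
\begin{enumerate}
\item Weiss' bound on the Morse perfection of the Milnor sphere \cite{Wei93} shows that, for large $i$, the generator of $\bP_{4i}$ does not come from $\Diff_\partial(D^8)$. By the two proofs above, the map $\pi_{4i}\,\cS(S^8)\to\pi_{4i}\,\bS(S^8)$ is then not surjective. So the prime $2$ has to be excluded.
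\item In Corollary \ref{cor:euclidean}, the image of $\pi_n(\rG/\Top)$ cannot be replaced by all of $\pi_n(\rB\Top)$. At an odd prime $p$, the latter group surjects onto the stable stem $\pi_n(\rB\rG)$. The classes that come from $\rB\Top(d)$ desuspend to $\pi_{n+d-1}(S^d)$. The $p$-torsion in $\pi_*(S^d)$ has bounded exponent, whereas that in the stable stems does not.
\end{enumerate}
\end{rem}

\end{document}
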